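\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm,enumitem}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{crl}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{eg}{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\ze}{\zeta}
\newcommand{\vph}{\varphi}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\one}{\mathbf 1}
\newcommand{\wh}{\widehat}
\newcommand{\lr}[1]{\langle#1\rangle}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{The Boundary Problem for Holomorphic Curves\\
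in Almost Complex Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We characterize the closed real curves that bound pseudo-holomorphic curves
in almost complex Stein manifolds and in compact symplectic manifolds of any dimension.
The criteria are positivity conditions on integrals of one-forms.
For integrable structures, they are due to Alexander-Wermer and Harvey-Lawson.
They follow from a local theorem, valid for every smooth almost complex structure:
a positive current bounded by a smooth curve with integer multiplicities is the sum of
a pseudo-holomorphic curve with the same boundary and a closed positive current.
The proof uses no holomorphic functions.
It rests on a Jensen-type inequality for the product of the current with itself near the diagonal.
\end{abstract}

\tableofcontents

\section{Introduction}
\label{intro_sec}

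The boundary problem asks which closed real curves bound complex curves.
In~$\C^n$, it was solved in terms of moments of holomorphic forms by
Wermer~\cite{We} and Harvey-Lawson~\cite{HL1}.
Alexander-Wermer~\cite{AW} characterized the boundaries of curves with positive
multiplicities by inequalities, and Harvey-Lawson~\cite{HL2} obtained criteria of this kind
in arbitrary complex manifolds.
These results ultimately construct the curve from holomorphic projections and Cauchy integrals.
A general almost complex manifold has no non-constant holomorphic functions, even locally,
and so this construction is not available for the pseudo-holomorphic curves
of symplectic topology.

One half of the theory does not require integrability.
The Hahn-Banach Theorem characterizes the boundaries of positive \emph{currents};
see \cite{Su} and~\cite{HL3}.
However, a positive current may be spread over an open set.
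The regularity theorems of \cite{RT} and~\cite{DSS} produce a curve only from
a current already known to be integer rectifiable.
Theorem~\ref{main_thm} supplies the missing step.
It yields Theorems~\ref{stein_thm} and~\ref{closed_thm}, which solve the boundary problem
in almost complex Stein manifolds and in compact symplectic manifolds.
To our knowledge, the problem was open in both settings for non-integrable structures.

We detect the part of a current~$T$ carried by curves from the behavior of $T\!\times\!T$
near the diagonal.
In complex manifolds, this is the point of view of the density theory of Dinh-Sibony~\cite{DS}.
Our use of logarithmic cutoffs and the Cauchy-Schwarz inequality is modeled on
the extension theorems of Skoda~\cite{Sk} and El~Mir~\cite{EM}.
Related results in almost complex manifolds include the pluripolarity of curves~\cite{Ro}
and the extension of currents across pluripolar sets~\cite{El};
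in these, the exceptional set is given in advance.
The new ingredients here are Lemma~\ref{jensen_lmm}, whose error term depends only on
the $C^1$-norm of the test function, and its application to test functions with a corner
along the boundary curve.

\subsection{A decomposition theorem for positive currents}
\label{main_subs}

Let $(X,J)$ be a smooth almost complex manifold with a $J$-invariant Riemannian metric~$g$.
A two-form~$\be$ is \textsf{$J$-nonnegative} if $\be(v,Jv)\!\ge\!0$ for all $v\!\in\!TX$.
It \textsf{tames~$J$} if the inequality is strict whenever $v\!\neq\!0$.
For a function~$\vph$, we set $d^c\vph\!=\!-d\vph\!\circ\!J$.

A two-dimensional current~$T$ is \textsf{positive} if $T(\be)\!\ge\!0$ for all
compactly supported $J$-nonnegative forms~$\be$.
Such a current has locally finite mass measure~$\|T\|$.
Its \textsf{density}, or Lelong number, at $x\!\in\!X$ is
$$\theta_T(x)=\lim_{r\to0}\frac{\|T\|(\{y\!:d_g(x,y)\!<\!r\})}{\pi r^2}\,.$$
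Outside of $\supp\partial T$, this limit exists and is upper semicontinuous.
This is well known; a proof is included in Lemma~\ref{lelong_lmm}.

\begin{dfn}\label{chain_dfn}
\begin{enumerate}[label=(\arabic*)]
\item A \textsf{scarred curve} in~$X$ is a closed integer rectifiable one-current of
locally finite mass whose support is a smooth one-dimensional submanifold
outside of a closed set of zero length.
\item A \textsf{$J$-holomorphic chain} is a positive integer rectifiable two-current.
\end{enumerate}
\end{dfn}

Every oriented link with integer multiplicities is a scarred curve; corners and
finitely many crossings are allowed as well.
By~\cite{DSS}, an integer rectifiable two-current calibrated by a smooth, not necessarily closed,
form has a discrete interior singular set.
Thus, away from its boundary and a discrete set, a $J$-holomorphic chain is
an embedded $J$-holomorphic curve with locally constant positive integer multiplicities.

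\begin{thm}\label{main_thm}
Suppose $(X,J)$ is a smooth almost complex manifold, $\Ga$ is a scarred curve in~$X$,
and $T$ is a positive current with $\partial T\!=\!\Ga$.
Then
\begin{equation}\label{Vdfn_e}
V=\frac{\lfloor\theta_T\rfloor}{\theta_T}\,T,\qquad\hbox{with}\quad \frac00=0,
\end{equation}
is a $J$-holomorphic chain and $\partial V\!=\!\Ga$.
In particular, $T\!=\!V\!+\!R$ for a closed positive current~$R$.
\end{thm}

The support of~$\Ga$ has zero $\|T\|$-measure, and so \eqref{Vdfn_e} is well-defined.
The theorem involves no compactness, convexity, or tameness assumption.

\begin{eg}\label{holder_eg}
The conclusion fails for H\"older structures of every exponent less than~$1$.
Let $(z,w)$ be the coordinates on~$\C^2$, $t\!=\!\textnormal{Im}\,z$, $k\!\ge\!2$, and
$\chi$ be a compactly supported smooth function on~$\C$ equal to~$1$ on the unit disk.
The function
$$q(z,w)=\frac{ik}{2}\,\frac{w}{t}\,\chi(w/t^k)\quad\hbox{if}~t>0,\qquad
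q(z,w)=0\quad\hbox{if}~t\le0,$$
is H\"older of exponent $1\!-\!1/k$.
Let $J$ be the structure whose holomorphic graphs are the solutions of $w_{\bar z}\!=\!q(z,w)$.
The graphs $w\!=\!at^k$ over $\{t\!>\!0\}$, with $|a|\!\le\!1$, are $J$-holomorphic
and are all bounded by the real axis.
Their average over~$a$ is a positive current with the same boundary.
Its mass measure is absolutely continuous, and so it contains no curve.
\end{eg}

\begin{eg}\label{young_eg}
The conclusion also fails for general mass-minimizing currents.
There are smooth closed curves~$\Ga$ in~$\R^4$ such that $2\Ga$ bounds less than twice
the least area bounded by~$\Ga$; see~\cite{Wh}.
A real current of least mass with boundary~$\Ga$ is then smaller than every integral one.
\end{eg}

A \textsf{calibration} of degree two is a closed two-form~$\be$ which is at most~$1$ on every
oriented unit two-plane.
It \textsf{calibrates} a compactly supported current~$T$ if $T(\be)$ is the mass of~$T$.
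By the next statement, the real minimizers in Example~\ref{young_eg} admit no smooth calibration.

\begin{crl}\label{calib_crl}
Suppose $T$ is a compactly supported real two-current of finite mass in~$\R^N$ and
$\partial T$ is a scarred curve.
If $T$ is calibrated by a smooth calibration, then $T$ is integer rectifiable.
\end{crl}

\begin{proof}
We can assume that $N$ is even.
As observed in~\cite{Be}, the calibrated planes are locally complex lines for some smooth
orthogonal almost complex structure.
Indeed, write the calibration as $\be\!=\!g(Q\,\cdot,\cdot)$.
Near a given point, the eigenspaces of~$-Q^2$ with eigenvalues close to~$1$ span a smooth subbundle.
Take $J\!=\!Q(-Q^2)^{-1/2}$ on this subbundle and any orthogonal structure on its complement.
Since \eqref{Vdfn_e} does not involve~$J$, Theorem~\ref{main_thm} shows that $V$ is
integer rectifiable and $R\!=\!T\!-\!V$ is closed.
The mass of~$R$ is $R(\be)$, which vanishes because $\be$ is exact.
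\end{proof}

\subsection{Boundaries of pseudo-holomorphic curves}
\label{bdry_subs}

We call $(X,J)$ \textsf{Stein} if there is a smooth proper function
$\phi\!:X\!\to\![0,\infty)$ such that $dd^c\phi$ tames~$J$.

\begin{thm}\label{stein_thm}
Suppose $(X,J)$ is an almost complex Stein manifold and $\Ga$ is a compactly supported
scarred curve in~$X$.
Then $\Ga$ bounds a compactly supported $J$-holomorphic chain if and only if
\begin{equation}\label{stein_e}
\int_{\Ga}\al\ge0\qquad\hbox{for every one-form $\al$ such that $d\al$ is $J$-nonnegative}.
\end{equation}
This chain is then the only compactly supported positive current with boundary~$\Ga$.
\end{thm}

\begin{thm}\label{closed_thm}
Suppose $(X,\om)$ is a compact connected symplectic manifold, $\om$ tames~$J$,
and $\Ga$ is a scarred curve in~$X$.
\begin{enumerate}[label=(\arabic*)]
\item The curve $\Ga$ bounds a $J$-holomorphic chain if and only if
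$$a(\Ga)\equiv\sup\bigg\{\!-\!\int_{\Ga}\al\!:~\om\!+\!d\al~\hbox{tames}~J\bigg\}<\infty.$$
In this case, $a(\Ga)$ is the least $\om$-area of such a chain.
\item Let $\Sigma$ be a two-current with boundary~$\Ga$.
Then $\Sigma(\om')\!\ge\!0$ for all symplectic forms~$\om'$ taming~$J$ if and only if
there are a $J$-holomorphic chain~$V$ with boundary~$\Ga$ and a closed positive current~$R$
such that $[V\!+\!R\!-\!\Sigma]\!=\!0$ in $H_2(X;\R)$.
\end{enumerate}
\end{thm}

We deduce both theorems from Theorem~\ref{main_thm} by the duality argument
of \cite{Su,HL2,HL3}.
Let $K\!\subset\!X$ be compact and $W$ be a vector space of two-forms,
one of which tames~$J$ over~$K$.
Suppose $I\!:W\!\to\!\R$ is linear and is nonnegative on the forms taming~$J$ over~$K$.
We view two-forms as continuous functions on the compact space of complex lines in~$TX|_K$.
Adding small multiples of a taming form shows that $I$ is nonnegative on the elements of~$W$
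that are nonnegative as functions.
In particular, $I(\be)$ depends only on the function determined by~$\be$.
By the M.~Riesz Extension Theorem, $I$ is given by a nonnegative measure.
Thus,
\begin{equation}\label{riesz_e}
I=T|_W\qquad\hbox{for a positive current $T$ supported in $K$}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{stein_thm}]
The condition~\eqref{stein_e} is necessary by Stokes' Theorem.
If it holds, $\Ga$ vanishes on closed forms.
Thus, $I(d\al)\!=\!\Ga(\al)$ is well-defined on the space~$W$ of exact two-forms.
Choose $c$ so that $\phi\!<\!c$ on $\supp\Ga$ and let $K\!=\!\{\phi\!\le\!c\}$.
Suppose $d\al$ tames~$J$ over~$K$, and thus near~$K$.
If $\chi$ is a smooth convex function which vanishes on $(-\infty,c]$ and grows fast enough,
then $d(\al\!+\!d^c(\chi\!\circ\!\phi))$ is $J$-nonnegative on~$X$.
Therefore, $I(d\al)\!\ge\!0$.
By~\eqref{riesz_e}, $\Ga$ bounds a compactly supported positive current.

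Let $T\!=\!V\!+\!R$ be the decomposition of any such current.
Since $R(dd^c\phi)\!=\!0$, we find that $R\!=\!0$.
Thus, $T$ is a $J$-holomorphic chain.
If $T'$ is another such current, then so is $aT\!+\!(1\!-\!a)T'$ for an irrational $a\!\in\!(0,1)$.
The functions $\theta_T$, $\theta_{T'}$, and $a\theta_T\!+\!(1\!-\!a)\theta_{T'}$
are then integer-valued outside of a set of zero area.
It follows that $\theta_T\!=\!\theta_{T'}$ almost everywhere, and so $T\!=\!T'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{closed_thm}]
(1) If $V$ is positive, $\partial V\!=\!\Ga$, and $\om\!+\!d\al$ tames~$J$, then
$V(\om)\!+\!\Ga(\al)\!\ge\!0$.
Thus, $a(\Ga)\!\le\!V(\om)$.
Conversely, suppose $a(\Ga)\!<\!\infty$.
Then $\Ga$ vanishes on closed forms, and
$$I(c\,\om\!+\!d\al)=c\,a(\Ga)+\Ga(\al),\qquad c\!\in\!\R,$$
is well-defined.
If $c\,\om\!+\!d\al$ tames~$J$, then $c\!>\!0$;
otherwise, $d\al$ would be an exact symplectic form on~$X$.
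Thus, $I$ is nonnegative on such forms.
By~\eqref{riesz_e}, there is a positive current~$T$ with $\partial T\!=\!\Ga$
and $T(\om)\!=\!a(\Ga)$.
The chain provided by Theorem~\ref{main_thm} has area at most~$a(\Ga)$.

(2) The condition is clearly necessary.
For the converse, apply \eqref{riesz_e} to $I\!=\!\Sigma$ on the space of closed two-forms
and then use Theorem~\ref{main_thm}.
\end{proof}

Two parts of the classical theory in~$\C^n$ are not addressed here:
boundaries that are merely rectifiable, and Wermer's description of the entire hull of a curve.

\section{Local Preliminaries}
\label{prelim_sec}

This section recalls some facts about currents and sets up the estimates near the diagonal
that are used in Section~\ref{proof_sec}.

\subsection{Currents}
\label{currents_subs}

For a $k$-form~$\be$ and an oriented $k$-plane~$\ell$, we denote by $\be(\ell)$
the value of~$\be$ on an oriented orthonormal basis of~$\ell$.
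Every positive current can be written as
$$T(\be)=\int\be(\ell)\,d\mu_T(x,\ell)$$
for a Radon measure~$\mu_T$ on the bundle of complex lines in~$TX$.
By Wirtinger's Inequality, $\mu_T$ projects to~$\|T\|$.
We use the following standard facts.
\begin{enumerate}[label=(F\arabic*)]
\item If a two-current $T$ and its boundary have locally finite mass, then
$\|T\|$ vanishes on sets of zero area.
Furthermore, $hT$ and $\partial(hT)$ are locally flat chains for every bounded Borel function~$h$
\cite[4.1.12--4.1.21]{Fe}.
\item A locally flat one-chain supported in a set of zero length vanishes \cite[4.1.20]{Fe}.
A closed locally flat one-chain supported in a connected oriented embedded curve~$\ga$
equals~$m\ga$ for some $m\!\in\!\R$.
If it is the boundary of an integer rectifiable current of locally finite mass,
then $m$ is an integer \cite[4.1.31]{Fe}.
\item A closed two-current of locally finite mass whose density is a positive integer
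almost everywhere is integer rectifiable \cite[Theorem~32.1]{Si}.
\end{enumerate}

\subsection{Forms near the diagonal}
\label{forms_subs}

Let $U\!\subset\!\R^{2n}$ be a small ball around the origin, with $J$ and $g$ smooth near
its closure.
Let $T$ be a positive current of finite mass in~$U$.
We treat two situations simultaneously.
\begin{itemize}
\item In the \textsf{interior case}, $\partial T\!=\!0$.
We set $m\!=\!0$, $A\!=\!\emptyset$, and $t\!\equiv\!0$.
\item In the \textsf{boundary case}, $\partial T\!=\!m\ga$ for some $m\!>\!0$ and
a smooth oriented curve~$\ga$ through the origin.
We choose the coordinates so that $\ga$ is the first axis and
$J\partial_1\!=\!\partial_2$ along~$\ga$.
We denote the second coordinate by~$t$ and the part $t\!\le\!0$ of the first coordinate
two-plane by~$A$.
With the orientation $\partial_1\!\wedge\!\partial_2$, we have $\partial A\!=\!-\ga$.
\end{itemize}
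In both cases, the current
$$\wh T=T+mA$$
is closed in~$U$.
It is represented by a measure~$\mu$ on oriented two-planes,
the sum of $\mu_T$ and $m$ times the area measure on the tangent planes of~$A$.
These tangent planes need not be complex, but the rotation~$j$ by~$\pi/2$ in them satisfies
\begin{equation}\label{Aerr_e}
|jv-Jv|\le C|t||v|.
\end{equation}

Let $\om_x$ be the constant two-form on~$\R^{2n}$ which equals $g(J\cdot,\cdot)$ at $x\!\in\!U$.
Choose complex linear isometries $\Phi(x)\!:(T_xU,J,g)\!\to\!\C^n$ depending smoothly on~$x$
and define
$$\xi\!:U\!\times\!U\longrightarrow\C^n,\qquad \xi(x,y)=\Phi(x)(y\!-\!x).$$
After shrinking~$U$, we can assume that $|\xi|\!\le\!1/2$ and that $\om_0(\ell)\!\ge\!1/2$
for every complex line and every tangent plane~$\ell$ of~$A$.
For $u\!=\!(v,w)$,
\begin{equation}\label{xi_e}
d\xi(u)=\Phi(x)(w\!-\!v)+O(|\xi||v|),\qquad
d\xi(Jv,Jw)-i\,d\xi(u)=O(|\xi||u|).
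\end{equation}
The second estimate expresses the boundedness of an almost complex structure under
dilations normal to an almost complex submanifold, here the diagonal;
see \cite[Section~3.2]{Zi}.

Let $L\!\ge\!1$ be a real parameter and $\ep\!=\!\exp(-L)$.
All constants $C,c\!>\!0$ in the estimates below are independent of~$L$.
On~$\C^n$, let $\rho\!=\!(|\xi|^2\!+\!\ep^2)^{1/2}$.
The form $\varpi\!=\!dd^c\log\rho$ is of type~$(1,1)$, and
\begin{equation}\label{FS_e}
\varpi(a,ia)=2|a|_{\xi}^2,\qquad\hbox{where}\quad
\frac{\ep^2|a|^2}{\rho^4}\le
|a|_{\xi}^2\equiv\frac{|a|^2}{\rho^2}-\frac{|a\cdot\bar\xi|^2}{\rho^4}
\le\frac{|a|^2}{\rho^2}\,.
\end{equation}
In particular, $|\varpi(a,a')|\!\le\!2|a|_{\xi}|a'|_{\xi}$.
We also view $\rho$ as a function on $U\!\times\!U$ and set
$$s=\log\rho\in[-L,0],\qquad \psi=\xi^*(d^c\log\rho),\qquad
e=d\psi=\xi^*\varpi,\qquad \Om=e+2\La\wh\om.$$
Here $\wh\om\!=\!\om_0\!\oplus\!\om_0$ and $\La$ is a constant fixed in Lemma~\ref{point_lmm}.
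These forms are smooth, and $\Om$ is closed.

Let $\ell\!\subset\!T_xU$ and $\ell'\!\subset\!T_yU$ each be a complex line or
a tangent plane of~$A$.
We call the oriented four-plane $P\!=\!\ell\!\oplus\!\ell'$ \textsf{admissible} if
both summands are complex lines or if $t(x)\!\ge\!-\ep^2$.
Let $j$ be the complex structure on~$P$ rotating each summand by~$\pi/2$.
We write
$$\Om|_P=\Om'+\Om''$$
for the decomposition into $j$-invariant and $j$-anti-invariant parts.
For $\al,\al'\!\in\!P^*$, let
$$\al^c=-\al\!\circ\!j,\qquad \lr{\al,\al'}=\big(\al\!\wedge\!(\al')^c\!\wedge\!\Om'\big)(P),
\qquad B=\max_{u\in P,\,|u|=1}|d\xi(u)|_{\xi}\,.$$
Note that $1\!+\!B\!\le\!C/\rho$ and $|ds|\!\le\!C/\rho$.

\begin{lmm}\label{point_lmm}
If $\La$ is sufficiently large, independently of~$L$, the pairing $\lr{\cdot,\cdot}$ is
symmetric and nonnegative on every admissible plane~$P$.
Furthermore, for all $\al\!\in\!P^*$,
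\begin{gather}
\Om(\ell)\ge1,\qquad \Om(\ell')\ge1+c\,\ep^2\rho^{-4},\qquad
B^2\le C\big(\Om(\ell)+\Om(\ell')\big),\label{pos_e}\\
(e\!\wedge\!\Om)(P)\ge-C,\qquad
(ds\!\wedge\!\psi\!\wedge\!\Om)(P)\ge\tfrac12\lr{ds,ds}-C\rho^{-2},\label{lower_e}\\
\big|(ds\!\wedge\!\al^c\!\wedge\!\Om)(P)-\lr{ds,\al}\big|+
\big|(\al\!\wedge\!\psi\!\wedge\!\Om)(P)-\lr{ds,\al}\big|
\le C|\al|\frac{1\!+\!B}{\rho}\,.\label{switch_e}
\end{gather}
\end{lmm}

\begin{proof}
If $t(x)\!\ge\!-\ep^2$, then $t(x),t(y)\!\ge\!-C\rho$.
By \eqref{Aerr_e}, \eqref{xi_e}, and~\eqref{FS_e}, it follows that on every admissible plane
\begin{equation}\label{dbar_e}
d\xi(ju)=i\,d\xi(u)+E(u),\qquad\hbox{with}\quad
|E(u)|\le C\rho|u|,\quad |E(u)|_{\xi}\le C|u|.
\end{equation}
Thus, $e(u,ju)\!\ge\!2|d\xi(u)|_{\xi}^2-C|d\xi(u)|_{\xi}|u|$.
For $\La$ large,
\begin{equation}\label{tame_e}
(e\!+\!\La\wh\om)(u,ju)\ge|d\xi(u)|_{\xi}^2+|u|^2\qquad\forall\,u\!\in\!P.
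\end{equation}
The same inequality holds for~$\Om$.
Along with~\eqref{FS_e}, this gives~\eqref{pos_e}.

On a complex vector space of dimension two, the product of an invariant and an anti-invariant
two-form vanishes, and the square of an anti-invariant form is nonnegative.
Thus, the square of a taming form is positive.
The first bound in~\eqref{lower_e} now follows from \eqref{tame_e} and the identity
$$e\!\wedge\!\Om=(e\!+\!\La\wh\om)^2-\La^2\wh\om^2.$$
Since
$$\big(\al\!\wedge\!(\al')^c\big)(u,ju)=\al(u)\al'(u)+\al(ju)\al'(ju),$$
the invariant part of $\al\!\wedge\!(\al')^c$ is symmetric in $\al$ and~$\al'$.
The form $\al\!\wedge\!\al^c$ is invariant and nonnegative.
This gives the claims about the pairing and shows that
$(ds\!\wedge\!(ds)^c\!\wedge\!\Om)(P)\!=\!\lr{ds,ds}$.

By~\eqref{dbar_e} and the invariance of~$\varpi$, on~$P$ we have
$$|\Om''|\le C(1\!+\!B),\qquad |\Om|\le C(1\!+\!B^2)\le C\frac{1\!+\!B}{\rho},
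\qquad \psi=(ds)^c+\be^c\quad\hbox{with}~~|\be|\le C.$$
These three statements imply~\eqref{switch_e}.
They also give
$$(ds\!\wedge\!\psi\!\wedge\!\Om)(P)\ge\lr{ds,ds}+\lr{ds,\be}-C\rho^{-2},
\qquad \lr{\be,\be}\le C\rho^{-2}.$$
The second bound in~\eqref{lower_e} follows by the Cauchy-Schwarz inequality.
\end{proof}

\subsection{Mass bounds and densities}
\label{mass_subs}

Fix closed balls $K\!\subset\!K_1\!\subset\!U$ of different radii around the origin.
Let $\ze\!:U\!\to\![0,1]$ be a compactly supported smooth function equal to~$1$ near~$K_1$.
On $U\!\times\!U$, we always view $\ze$ as a function of~$y$.
Let
$$D=\big\{(x,y)\!\in\!K\!\times\!U\!:t(x)\!\ge\!-\ep^2\big\}.$$
Integrals over~$D$ are taken with respect to $\mu\!\otimes\!\mu$;
all planes appearing in them are admissible.
We write $B_r(x)\!=\!\{y\!:|\xi(x,y)|\!<\!r\}$.

\begin{lmm}\label{mass_lmm}
For all $x\!\in\!K$ and $r\!>\!0$, the $\mu$-measure of the planes over $B_r(x)$
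is at most~$Cr^2$.
If in addition $t(x)\!\ge\!-\ep^2$, then
\begin{equation}\label{slice_e}
\int\ze(y)\,\Om(\ell')\,d\mu(y,\ell')\le C.
\end{equation}
Furthermore,
\begin{equation}\label{mass_e}
\int_D\frac{\ze}{\rho^2}\le CL,\qquad \int_D\ze\,\frac{1\!+\!B}{\rho}\le C\sqrt L.
\end{equation}
\end{lmm}

\begin{proof}
Fix one of the two variables at a point $p\!\in\!K_1$ and view $\psi$, $e$, $\Om$, and~$\ze$
as depending on the other variable.
By Stokes' Theorem,
$$T(\ze e)=m\int_{\ga}\ze\psi-T(d\ze\!\wedge\!\psi).$$
The last term is bounded, since $d\ze$ vanishes near~$K_1$.
By~\eqref{xi_e},
$$\psi(\partial_1)=\pm\rho^{-2}\om_x(y\!-\!x,\partial_1)+O(1)$$
along~$\ga$.
If $h$ is the distance from $p$ to the first axis, then
$|\om_x(y\!-\!x,\partial_1)|\!\le\!Ch$ and $\rho^2\!\ge\!c(h^2\!+\!(x_1\!-\!y_1)^2)$.
Thus, the integral over~$\ga$ is bounded as well, and
\begin{equation}\label{Tbound_e}
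T(\ze\Om)\le C
\end{equation}
in either variable.
By~\eqref{pos_e}, this implies that $\|T\|(B_{\ep}(x))\!\le\!C\ep^2$.
Since $\ep\!\le\!\exp(-1)$ is arbitrary and $A$ is flat, the first claim follows.
Summing over dyadic annuli gives the first bound in~\eqref{mass_e}.

The integral in~\eqref{slice_e} equals $\wh T(2\La\ze\om_0\!-\!d\ze\!\wedge\!\psi)$,
because $\wh T$ is closed.
It is therefore bounded.
We next bound $\int_D\ze\,\Om(\ell)$ by integrating in~$x$ first.
If $y\!\not\in\!K_1$, the integrand is bounded.
If $y\!\in\!K_1$, the contribution of~$T$ is bounded by~\eqref{Tbound_e}.
So is the contribution of~$A$, since $A\!\cap\!\{t\!\ge\!-\ep^2\}$ has area at most $C\ep^2$
and $|\Om|\!\le\!C\ep^{-2}$.
By~\eqref{pos_e}, we conclude that $\int_D\ze(1\!+\!B)^2\!\le\!C$.
The second bound in~\eqref{mass_e} now follows from the first and the Cauchy-Schwarz inequality.
\end{proof}

Define
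$$F(s)=(1\!+\!s/L)^2-1,\qquad f=F'.$$
On $[-L,0]$, these functions satisfy
\begin{equation}\label{F_e}
-1\le F\le0,\qquad |F|\le\frac{2|s|}{L},\qquad 0\le f\le\frac2L,\qquad
f'=\frac{2}{L^2},\qquad f^2=\frac{4(1\!+\!F)}{L^2}\,.
\end{equation}
The smooth functions
\begin{equation}\label{Theta_e}
\Theta_L(x)=-\frac1{2\pi}\int\ze(y)F(s)\,\Om(\ell')\,d\mu(y,\ell')
\end{equation}
approximate the density of~$\wh T$ in the following sense.

\begin{lmm}\label{lelong_lmm}
Let $x\!\in\!K$ with $t(x)\!\ge\!0$.
Then $\theta_T(x)$ exists, $0\!\le\!\Theta_L(x)\!\le\!C$, and
\begin{gather}
\lim_{L\to\infty}\Theta_L(x)=\wh\theta(x)\equiv
\begin{cases}\theta_T(x),&\hbox{if}~x\!\not\in\!A;\\
\theta_T(x)+m/2,&\hbox{if}~x\!\in\!A;\end{cases}\label{Thetalim_e}\\
\lim_{r\to0}\,\limsup_{L\to\infty}\int_{B_r(x)}\big(1\!+\!F(s)\big)\,\Om(\ell')\,d\mu(y,\ell')=0.
\label{tail_e}
\end{gather}
In the interior case, $\theta_T$ is upper semicontinuous on~$K$.
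\end{lmm}

\begin{proof}
Let $\si_L$ be the projection of the measure $\Om(\ell')\,d\mu(y,\ell')$ to~$U$.
It is nonnegative by~\eqref{pos_e}, and so the bounds on~$\Theta_L$ follow from~\eqref{slice_e}.
For $r$ small, let
$$\nu(x,r)=\frac{1}{\pi r^2}\,\wh T\big(\one_{B_r(x)}\om_x\big).$$
As a form in~$y$, $\psi\!=\!\rho^{-2}\vartheta$, where $\vartheta\!=\!\om_x(y\!-\!x,\cdot)$
and $d\vartheta\!=\!2\om_x$.
The form $\psi\!-\!(r^2\!+\!\ep^2)^{-1}\vartheta$ vanishes at every point of~$\partial B_r(x)$.
Since $\wh T$ is closed, it follows that
\begin{equation}\label{LJ_e}
\si_L(B_r(x))=2\pi\nu(x,r)\frac{r^2}{r^2\!+\!\ep^2}+2\La\,\wh T\big(\one_{B_r(x)}\om_0\big)
\end{equation}
whenever $\partial B_r(x)$ carries no mass.
By continuity from the left, this holds for all small~$r$.
The last term in~\eqref{LJ_e} is $O(r^2)$ by Lemma~\ref{mass_lmm}.

Letting $L\!\to\!\infty$ in~\eqref{LJ_e}, we find that $\nu(x,r)$ is nondecreasing in~$r$
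up to a term of order~$r^2$.
It thus has a limit $\wh\theta(x)$ as $r\!\to\!0$, and $\wh\theta(x)\!\le\!\nu(x,r)\!+\!Cr^2$.
Since $\om_x(\ell')\!=\!1\!+\!O(r)$ for $\mu$-almost every plane over~$B_r(x)$,
this limit is the density of $\|T\|\!+\!m\|A\|$.
The set $A$ meets $\{t\!\ge\!0\}$ only along~$\ga$, where its density is~$1/2$.
Thus, $\theta_T(x)$ exists and $\wh\theta(x)$ is as in~\eqref{Thetalim_e}.
In the interior case, the uniform bound
$\theta_T(x)\!\le\!\|T\|(B_r(x))/\pi r^2\!+\!Cr$ gives the upper semicontinuity.

Fix $N$ large and $r$ small.
As $L\!\to\!\infty$, the function $F(s)$ converges uniformly to~$-1$ on $B_{N\ep}(x)$
and to~$0$ outside of~$B_r(x)$.
By~\eqref{LJ_e},
$$\si_L(B_{N\ep}(x))\longrightarrow2\pi\wh\theta(x)\frac{N^2}{N^2\!+\!1},\qquad
\si_L(B_r(x))\longrightarrow2\pi\nu(x,r)+O(r^2).$$
Both limits tend to $2\pi\wh\theta(x)$ as $N\!\to\!\infty$ and $r\!\to\!0$.
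This implies \eqref{Thetalim_e} and~\eqref{tail_e}.
\end{proof}

\section{Proof of Theorem~\ref{main_thm}}
\label{proof_sec}

The theorem follows from the next two propositions, which are proved in
Sections~\ref{interior_subs} and~\ref{edge_subs}.
For integrable~$J$, the first one is a consequence of Siu's Theorem~\cite{Siu}.

\begin{prp}\label{interior_prp}
If $T$ is a closed positive current, then so is $\theta_TT$.
\end{prp}

\begin{prp}\label{edge_prp}
Suppose $T$ is a positive current, $\ga$ is a nonempty smooth oriented curve, and
$\partial T\!=\!m\ga$ for some $m\!\in\!\R\!-\!\{0\}$.
If $\theta_T$ equals a constant~$\theta_0$ almost everywhere with respect to~$\|T\|$, then
$|m|\!<\!2\theta_0$.
\end{prp}

Let $T$ and $\Ga$ be as in Theorem~\ref{main_thm}, $\theta\!=\!\theta_T$, and
$X^*\!=\!X\!-\!\supp\Ga$.
By~(F1), $\|T\|$ is concentrated on~$X^*$.
We first show that
\begin{equation}\label{hclosed_e}
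\partial\big(h(\theta)T\big)=0\quad\hbox{in}~X^*
\end{equation}
for every bounded Borel function $h\!:[0,\infty)\!\to\!\R$.

If $k\!\ge\!0$ is a locally bounded Borel function on~$X^*$, then
\begin{equation}\label{leb_e}
\theta_{kT}=k\theta\qquad\hbox{$\|T\|$-almost everywhere}
\end{equation}
by the Lebesgue-Besicovitch Differentiation Theorem.
If $kT$ is closed in~$X^*$, then so are $\theta T$, $k^2\theta T$, and $(k\!+\!1)^2\theta T$,
by Proposition~\ref{interior_prp} applied to $T$, $kT$, and $(k\!+\!1)T$.
Thus, $k\theta T$ is closed as well.
By induction, \eqref{hclosed_e} holds for all polynomials~$h$.
Since $\theta$ is locally bounded on~$X^*$, it holds for all continuous~$h$.
It is preserved by bounded pointwise limits, and so holds in general.

In particular, the current~$V$ in~\eqref{Vdfn_e} is closed in~$X^*$.
By~\eqref{leb_e}, its density is a positive integer $\|V\|$-almost everywhere.
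By~(F3), $V$ is a $J$-holomorphic chain.
It remains to determine its boundary.

Restrict to an open set in which $\Ga\!=\!m\ga$ for an integer~$m$ and
a connected smooth oriented curve~$\ga$.
By \eqref{hclosed_e}, (F1), and~(F2),
$$\partial\big(h(\theta)T\big)=m(h)\ga$$
for some $m(h)\!\in\!\R$.
If $\al$ is a compactly supported one-form with $\int_{\ga}\al\!=\!1$,
then $m(h)\!=\!(h(\theta)T)(d\al)$.
Thus, there is a finite signed measure~$\tau$ on $[0,\infty)$ such that
$$m(h)=\int h\,d\tau,\qquad \tau\big([0,\infty)\big)=m.$$

The positive current $\one_{\{\theta=0\}}T$ has zero density almost everywhere.
By Proposition~\ref{edge_prp} with $\theta_0\!=\!0$, it has no boundary along~$\ga$.
This means that
\begin{equation}\label{tau0_e}
\tau(\{0\})=0.
\end{equation}
Next let $S\!\subset\![a,\infty)$ be a Borel set, with $a\!>\!0$.
The positive current $\one_S(\theta)\theta^{-1}T$ has density~$1$ almost everywhere
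and is integer rectifiable by~(F3).
Its boundary multiplicity is an integer by~(F2).
By Proposition~\ref{edge_prp} with $\theta_0\!=\!1$,
\begin{equation}\label{tau1_e}
\int_S\frac{d\tau(u)}{u}\in\{-1,0,1\}.
\end{equation}

By \eqref{tau1_e} and the Hahn Decomposition Theorem, the positive and negative parts of
$u^{-1}d\tau(u)$ take only the values $0$ and~$1$ on $(0,\infty)$.
Each of them is therefore zero or a unit point mass.
Along with~\eqref{tau0_e}, this gives
$$\tau=p\,\de_p-q\,\de_q\qquad\hbox{for some}\quad p,q\ge0,\quad p-q=m.$$
Since $m$ is an integer, the boundary multiplicity of~$V$ along~$\ga$ is
$\lfloor p\rfloor\!-\!\lfloor q\rfloor\!=\!m$.

The locally flat chain $\partial V\!-\!\Ga$ is thus supported in a set of zero length.
It vanishes by~(F2).
Finally, $R\!=\!T\!-\!V$ is positive, because $\lfloor\theta\rfloor\!\le\!\theta$.
This establishes Theorem~\ref{main_thm}, given the two propositions.

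\subsection{A Jensen-type inequality}
\label{jensen_subs}

Both propositions are local.
For the rest of the paper, we use the setup of Sections~\ref{forms_subs} and~\ref{mass_subs}.
The product current $Z\!=\!\wh T\!\times\!\wh T$ is closed in $U\!\times\!U$ and is given~by
$$Z(\Xi)=\int\Xi(\ell\!\oplus\!\ell')\,d\mu(x,\ell)\,d\mu(y,\ell').$$
Functions and forms supported in~$K$ are pulled back to $U\!\times\!U$ from the first factor.
If $\be$ is such a two-form, then
$(\be\!\wedge\!\Om)(\ell\!\oplus\!\ell')\!=\!\be(\ell)\Om(\ell')$.
Thus, $Z(\ze F\be\!\wedge\!\Om)\!=\!-2\pi\wh T(\Theta_L\be)$ by~\eqref{Theta_e}.

Let $\al$ be a one-form supported in~$K$.
Expanding $Z(d(\ze F\al\!\wedge\!\Om))\!=\!0$, we obtain
\begin{equation}\label{stokes1_e}
2\pi\,\wh T(\Theta_L\,d\al)=Z\big(\ze f\,ds\!\wedge\!\al\!\wedge\!\Om\big)
+O\big(\|\al\|_{C^0}/L\big).
\end{equation}
The error is the term containing~$d\ze$.
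On its support, $\rho$ is bounded below, and so $\Om$ is bounded and $F\!=\!O(1/L)$.

\begin{lmm}\label{jensen_lmm}
If $\vph\!\ge\!0$ is a smooth function supported in $K\!\cap\!\{t\!\ge\!-\ep^2\}$, then
\begin{equation}\label{jensen_e}
\frac{1}{L^2}\int_D\vph\,\ze\,\lr{ds,ds}+2\pi\,\wh T\big(\Theta_L\,dd^c\vph\big)
\le\frac{C\|\vph\|_{C^1}}{\sqrt L}\,.
\end{equation}
\end{lmm}

\begin{proof}
We can assume that $\|\vph\|_{C^1}\!=\!1$.
Expanding $Z(d(\vph\ze f\psi\!\wedge\!\Om))\!=\!0$ and estimating the term containing~$d\ze$
as above gives
\begin{equation}\label{stokes2_e}
Z\big(\vph\ze(f'ds\!\wedge\!\psi+fe)\!\wedge\!\Om\big)
+Z\big(\ze f\,d\vph\!\wedge\!\psi\!\wedge\!\Om\big)=O(1/L).
\end{equation}
By \eqref{lower_e}, \eqref{F_e}, and the first bound in~\eqref{mass_e},
the first term in~\eqref{stokes2_e} is at least
$$\frac{1}{L^2}\int_D\vph\,\ze\,\lr{ds,ds}-\frac{C}{L}\,.$$

On a plane~$P$ over~$D$, the covectors $d^c\vph$ and $(d\vph)^c$ agree if $\ell$ is complex.
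Otherwise, they differ by at most $C\ep^2$, by~\eqref{Aerr_e}.
Since $\ep^2|ds||\Om|\!\le\!C/\rho$, \eqref{switch_e} gives
$$\big|(d\vph\!\wedge\!\psi\!\wedge\!\Om)(P)-(ds\!\wedge\!d^c\vph\!\wedge\!\Om)(P)\big|
\le C\frac{1\!+\!B}{\rho}\,.$$
We multiply this by $\ze f\!\le\!2\ze/L$ and integrate.
By the second bound in~\eqref{mass_e} and by \eqref{stokes1_e} with $\al\!=\!d^c\vph$,
the second term in~\eqref{stokes2_e} equals
$$2\pi\,\wh T\big(\Theta_L\,dd^c\vph\big)+O\big(1/\sqrt L\big).$$
This establishes~\eqref{jensen_e}.
\end{proof}

\subsection{The interior case}
\label{interior_subs}

We now prove Proposition~\ref{interior_prp}; thus, $\wh T\!=\!T$.
Let $\al$ be a one-form supported in the interior of~$K$.
Choose $\vph\!\ge\!0$ supported in~$K$ and equal to~$1$ on $\supp\al$.
Since the functions $\Theta_L$ are uniformly bounded on~$K$, Lemma~\ref{jensen_lmm} gives
\begin{equation}\label{energy_e}
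\frac{1}{L^2}\int_D\vph\,\ze\,\lr{ds,ds}\le C.
\end{equation}
In this subsection, the constants may depend on $\al$ and~$\vph$.

Let $\al_1\!=\!\al\!\circ\!J$, so that $\al\!=\!\al_1^c$.
By \eqref{stokes1_e}, \eqref{switch_e}, and~\eqref{mass_e},
$$2\pi\,T(\Theta_L\,d\al)=\int_D\ze f\,\lr{ds,\al_1}+O\big(1/\sqrt L\big).$$
Fix $r\!>\!0$ small.
The part of this integral over $\{|\xi|\!\ge\!r\}$ tends to~$0$ as $L\!\to\!\infty$,
because $f\!\le\!2/L$.
Since $\al_1$ comes from the first factor, $\lr{\al_1,\al_1}\!\le\!C\,\Om(\ell')$.
By the Cauchy-Schwarz inequality, \eqref{energy_e}, and the last identity in~\eqref{F_e},
the square of the remaining part is at most
$$C\int_K\bigg(\int_{B_r(x)}\big(1\!+\!F(s)\big)\,\Om(\ell')\,d\mu(y,\ell')\bigg)d\|T\|(x).$$
The inner integral is uniformly bounded by~\eqref{slice_e}.
By \eqref{tail_e} and Fatou's Lemma, this expression tends to~$0$
as $L\!\to\!\infty$ and then $r\!\to\!0$.
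Thus, $T(\Theta_L\,d\al)\!\to\!0$.
By \eqref{Thetalim_e} and dominated convergence, we conclude that
$$(\theta_TT)(d\al)=0.$$
This completes the proof of Proposition~\ref{interior_prp}.

\subsection{The boundary case}
\label{edge_subs}

It remains to prove Proposition~\ref{edge_prp}.
Reversing the orientation of~$\ga$ if necessary, we can assume that $m\!>\!0$.
Suppose, contrary to the claim, that $m\!\ge\!2\theta_0$.

We first note that $\theta_T\!>\!0$ on $\ga\!\cap\!K$.
Indeed, let $\chi\!\ge\!0$ be supported in $B_r(x)$, with $x\!\in\!\ga$,
equal to~$1$ on $B_{r/2}(x)$, and such that $|d\chi|\!\le\!C/r$.
Then
$$c\,mr\le m\int_{\ga}\chi\,dy_1=T(d\chi\!\wedge\!dy_1)\le\frac{C}{r}\,\|T\|(B_r(x)).$$
The points at which $\theta_T\!=\!\theta_0$ are dense in $\supp T$,
and $\theta_T$ is upper semicontinuous outside of~$\ga$.
By~\eqref{Thetalim_e}, it follows that within $K\!\cap\!\{t\!\ge\!0\}$
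\begin{equation}\label{gap_e}
\wh\theta\ge\theta_0\quad\hbox{on}~~\supp T-\ga,\qquad\quad
\wh\theta>m/2\ge\theta_0\quad\hbox{on}~~\ga.
\end{equation}

Let $\eta\!\ge\!0$ be a smooth function supported in~$K$ with $\eta(0)\!>\!0$.
For $\de\!>\!0$, choose a smooth convex function $\kappa_{\de}\!:\R\!\to\!\R$ such that
$\kappa_{\de}\!=\!0$ on $(-\infty,-\de]$ and $\kappa_{\de}'\!=\!1$ on $[0,\infty)$.
The functions $\vph_{\de}\!=\!\kappa_{\de}(t)\eta$ are nonnegative and
are bounded in~$C^1$ as $\de\!\to\!0$.
Furthermore,
\begin{equation}\label{kink_e}
dd^c\vph_{\de}=\eta\,\kappa_{\de}''(t)\,dt\!\wedge\!d^ct+\be_{\de},
\end{equation}
where the forms $\be_{\de}$ are uniformly bounded and converge pointwise to
$$\be=\one_{\{t\ge0\}}\,dd^c(t\eta).$$

Let $\la_{\de}$ be the projection to~$U$ of the measure
$$\eta\,\kappa_{\de}''(t)\,(dt\!\wedge\!d^ct)(\ell)\,d\mu(x,\ell).$$
The form $dt\!\wedge\!d^ct$ is $J$-nonnegative, and its restriction to~$A$ is
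$(1\!+\!O(t))\,dy_1\!\wedge\!dt$.
Thus, $\la_{\de}\!\ge\!0$ for $\de$ small.
Since $\wh T(dd^c\vph_{\de})\!=\!0$, the mass of $\la_{\de}$ is $-\wh T(\be_{\de})$,
which is bounded.
Along some sequence $\de\!\to\!0$, the measures $\la_{\de}$ therefore converge to
a measure $\la\!\ge\!0$.
It is supported in $K\!\cap\!\{t\!=\!0\}\!\cap\!(\ga\!\cup\!\supp T)$.
Since $A$ has no mass in $\{t\!\ge\!0\}$,
\begin{equation}\label{lambda_e}
\la(U)+T(\be)=0,\qquad \la(\ga)\ge m\int_{\ga}\eta\,dy_1>0.
\end{equation}
The lower bound here is the contribution of~$A$ to~$\la$.

Fix~$L$.
Lemma~\ref{jensen_lmm} applies to~$\vph_{\de}$ whenever $\de\!\le\!\ep^2$.
We drop the nonnegative first term in~\eqref{jensen_e} and let $\de\!\to\!0$ along the above sequence.
By \eqref{kink_e} and the continuity of~$\Theta_L$,
$$\int\Theta_L\,d\la+T(\Theta_L\be)\le\frac{C}{\sqrt L}\,.$$
Neither $\la$ nor $\be$ depends on~$L$, and both are supported in $K\!\cap\!\{t\!\ge\!0\}$.
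By Lemma~\ref{lelong_lmm} and dominated convergence,
$$\int\wh\theta\,d\la+T(\wh\theta\be)\le0.$$
By~(F1), $\|T\|(\ga)\!=\!0$.
Thus, $\wh\theta\!=\!\theta_0$ at $\|T\|$-almost every point of $K\!\cap\!\{t\!\ge\!0\}$.
Along with the identity in~\eqref{lambda_e}, this gives
$$\int\big(\wh\theta-\theta_0\big)\,d\la\le0.$$
By~\eqref{gap_e}, the integrand is nonnegative on $\supp\la$ and is positive on~$\ga$.
Since $\la(\ga)\!>\!0$, this is a contradiction.
This completes the proofs of Proposition~\ref{edge_prp} and Theorem~\ref{main_thm}.

\end{document}
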